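# Internal languages for ∞-categories with higher inductive types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the internal language conjecture for homotopy type theory with inductive and higher inductive types. The type theories we treat have Σ-, Π- and identity types, function extensionality, optionally a cumulative hierarchy of univalent universes, and any list of higher inductive-inductive types from a general schema. Point constructors compute judgmentally, and the universes are strictly closed under the type formers. We show that the models of such a theory, localized at the weak equivalences, form the ∞-category of locally cartesian closed ∞-categories with the corresponding initial algebras and univalent arrows. The main step is a coherence theorem for ∞-type theories. It rests on a cofibrant replacement of algebras that commutes with substitution and preserves size.

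## 1 Introduction

Homotopy type theory (Univalent Foundations Program 2013) serves as a language for ∞-categories, and most of its applications involve *inductive* or *higher inductive types* such as natural numbers, spheres, pushouts and truncations. The *internal language conjectures* of Kapulkin and Lumsdaine (2018) ask for a precise justification of this use. They predict that the strict models of a type theory, localized at the weak equivalences, form an ∞-category of structured ∞-categories.

Several cases have been settled. For Σ-types and intensional identity types, Kapulkin and Szumiło (2019) proved a version for tribes, and Nguyen and Uemura (2022) proved the conjecture as stated. The latter also outlined the case of Π-types, whose version for tribes is due to Cherradi (2025). Building on Apol and Petrowitsch (2025), Maruyama (2026) and Petrowitsch (2026) recently added univalent universes, the first as a property of models and the second as a chosen hierarchy. None of these type theories has natural numbers or higher inductive types. Nguyen and Uemura leave that extension open and note that their splitting construction does not apply to it.

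There are two difficulties. An inductive type in an ∞-category $\mathcal C$ is initial only among algebras in $\mathcal C$. It is therefore not the inductive type of the presheaf ∞-topos in which $\mathcal C$ is strictified, and its computation rules hold only up to homotopy. Moreover, the usual construction of higher inductive types in a model category (Lumsdaine and Shulman 2020) involves fibrant replacement, which does not preserve the size of fibers. Shulman (2019, §11) accordingly leaves open whether universes can be closed under parametrized higher inductive types, even in one Grothendieck ∞-topos. Cherradi (2022) outlines an interpretation of inductive types in a single elementary ∞-topos.

In this paper we prove the conjecture with these types included (Theorem 5.4). Our schema covers natural numbers, sums, W-types, inductive families, pushouts, truncations, and the higher inductive-inductive Cauchy reals. As in the book on homotopy type theory, computation is judgmental on point constructors and propositional on path constructors. For example, the type theory with $0$, $+$, $\mathbb N$, W-types, pushouts and univalent universes is the internal language of locally cartesian closed ∞-categories with finite colimits, a natural numbers object, W-types and a hierarchy of univalent arrows closed under them. We also treat the convention that every type lies in some universe (Theorem 5.9). With no inductive types beyond identity types, this is Petrowitsch's theorem, up to the presentation of the universes.

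Like Petrowitsch, we follow the strategy of Nguyen and Uemura. We lift a type theory $\mathbb T$ to an *∞-type theory* $\mathbb T_\infty$, in which equations become homotopies, and use Shulman's model toposes to show that cofibrant models of $\mathbb T_\infty$ are strict (Theorem 4.1). For our theories this also solves the coherence problem posed by Uemura (2022). The new ingredient concerns computation rules. If an algebra is *cofibrant*, then every eliminator that computes up to homotopy can be deformed into one that computes strictly. We replace a given algebra by the initial algebra over it with chosen fillers against monomorphisms. This takes place entirely over the given algebra and needs no fibrant replacement, so it is stable under substitution and preserves size.

Adding lifting operations as constructors is an idea of Lumsdaine and Shulman (2020) and of Coquand, Huber and Mörtberg (2018), and our replacement is an inductive-inductive form of the W-types with reductions of Swan (2018). Our signatures are a categorical variant of those of Kaposi and Kovács (2020). The comparison of induction with initiality goes back to Awodey, Gambino and Sojakova (2017) and Sojakova (2015). For the construction of cumulative hierarchies by realignment, see Gratzer, Shulman and Sterling (2022).

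**Organization.** Section 2 collects the results we use. Section 3 defines ∞-type theories with universes and inductive types. We prove the coherence theorem in Section 4 and the internal language theorem in Section 5. Section 6 lists what remains open.

## 2 Preliminaries

We assume that every set belongs to a Grothendieck universe, and we pass to a larger universe when a construction needs it. Maruyama and Petrowitsch also assume an unbounded supply of inaccessible cardinals.

### 2.1 ∞-type theories

We cite Nguyen and Uemura (2022) as [NU]. An *∞-category with representable maps* is a finitely complete ∞-category with a class of exponentiable arrows that contains the identities and is closed under composition and pullback. Morphisms preserve finite limits, representable arrows and pushforwards along them. An *∞-type theory* is a small ∞-category with representable maps. It may be presented by generators and relations.

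A *model* $M$ of $\mathbb T$ is an ∞-category $M(*)$ with a terminal object, together with a morphism from $\mathbb T$ to presheaves on $M(*)$. It is *democratic* if every object of $M(*)$ arises by iterated context extension. The ∞-category $\mathrm{Th}(\mathbb T)$ of *theories* consists of the left exact functors from $\mathbb T$ to spaces. We write $y(x)=\mathbb T(x,-)$. We use three facts.

- Taking global sections is an equivalence from democratic models to theories [NU, §4.4]. We identify the two.
- A morphism of models over a functor $f$ is an interpretation of $\mathbb T$ in maps of presheaves over $f$ [NU, §3.4]. Thus models and their morphisms can be described generator by generator.
- The slice $\mathbb T/x$ is obtained by adjoining a global section of $x$, and $\mathrm{Th}(\mathbb T/x)\simeq y(x)/\mathrm{Th}(\mathbb T)$ [NU, §§3.5, 4.3].

The *truncation* $\tau\colon\mathbb T_\infty\to\mathbb T$ is the universal morphism to a 1-type theory. It reads the generating homotopies as equations. The functor $\tau^*$ identifies $\mathrm{Th}(\mathbb T)$ with the set-valued $\mathbb T_\infty$-theories. Indeed, the sections of a democratic model over any context are fibers of maps between values of its theory [NU, §4.4], so the set-valued theories are the models landing in 0-truncated presheaves. In our examples $\mathrm{Th}(\mathbb T)$ is the category of contextual categories with the given type formers.

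### 2.2 Arities and cofibrations

All our ∞-type theories have a single generating representable arrow $\partial\colon \mathrm{El}\to\mathrm{Ty}$. By the initiality argument of [NU, §5.3], their representable arrows are the finite composites of pullbacks of $\partial$. An object is a *context* if its arrow to $1$ is representable.

**Definition 2.1.** An *arity arrow* is a finite composite of arrows of the forms
$$\delta_*(\Delta\times \mathrm{Ty})\to\Theta,\qquad \delta_*(A^*\mathrm{El})\to\Theta,$$
where $\delta\colon\Delta\to\Theta$ is representable and $A\colon\Delta\to \mathrm{Ty}$. These declare a *type variable* and a *term variable*, respectively. An *arity* is an object with a decomposition of its arrow to $1$ as an arity arrow.

Arities are the possible lists of premises of a rule. Let $P$ be the polynomial functor of $\partial$. The *generating cofibrations* are $y(P^k1)\to y(P^k\mathrm{Ty})$ and $y(P^k\mathrm{Ty})\to y(P^k\mathrm{El})$ for $k\ge0$. A *cofibration* is a transfinite composite of their pushouts. Each declaration of a variable gives such a pushout, so $y(\Theta)$ is cofibrant for every arity $\Theta$.

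A *trivial fibration* is a morphism with the right lifting property against cofibrations. Equivalently, types and terms lift along it in every context [NU, §6.1]. Then contexts, substitutions, and elements along arity arrows lift as well. The generating cofibrations have cofibrant domains, so if $f$ and $gf$ are trivial fibrations, then so is $g$.

Let $\mathbb I_\infty$ be generated by $\partial$ with unit, Σ- and intensional identity types, and let $\mathbb I$ be its truncation. An arrow with codomain $B$ in a finitely complete ∞-category $\mathcal C$ is *univalent* if pulling it back gives a monomorphism $\mathcal C(\Gamma,B)\to(\mathcal C/\Gamma)^\simeq$ for all $\Gamma$. A democratic model is *extensional* if $\partial$ is univalent in it and reflexivity identifies each identity type with a diagonal. For $\mathbb T_\infty$ under $\mathbb I_\infty$, the extensional models form a reflective subcategory $\mathrm{Th}(\mathbb T^e)\subset \mathrm{Th}(\mathbb T_\infty)$, where $\mathbb T^e$ is obtained by inverting two arrows.

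**Theorem 2.2** ([NU, §§5.3, 6.1]; see also Petrowitsch 2026, Proposition 4.30).

1. Extensional models of $\mathbb I_\infty$ are equivalent to small finitely complete ∞-categories. The model $R(\mathcal C)$ has base $\mathcal C$, its types over $\Gamma$ form $(\mathcal C/\Gamma)^\simeq$, and its terms are sections.
2. Trivial fibrations between these models are invertible.
3. For $M\in\mathrm{Th}(\mathbb I)$, let $LM$ be the localization of $M(*)$ at the homotopy equivalences. The reflection of $M$ into extensional models is a trivial fibration $\eta\colon M\to R(LM)$.

If $M$ also has Π-types with the η-rule and function extensionality, then $LM$ is locally cartesian closed and $\eta$ sends Π-types to pushforwards (Kapulkin 2017; Cisinski 2019, Proposition 7.6.16).

**Proposition 2.3** (Cisinski 2019, 7.6.15, as used in [NU, §6.1]). Let $\mathcal C$ be a cocomplete category with a class of cofibrations containing the isomorphisms and closed under composition and pushout. Let $F\colon\mathcal C\to\mathcal D$ be a functor to a finitely cocomplete ∞-category. Suppose that:

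1. $F$ preserves the initial object and pushouts of cofibrations along arrows between cofibrant objects;
2. every arrow is a cofibration followed by an arrow inverted by $F$;
3. for cofibrant $K$, every arrow out of $FK$ is equivalent under $FK$ to the image of an arrow out of $K$.

Then $F$ is the localization at the arrows it inverts.

### 2.3 Simplicial presheaves

Every presheaf ∞-category is a localization $\gamma\colon\mathbf X\to\mathcal X$ of a category of simplicial presheaves on a simplicial category, with the injective model structure. This model structure is simplicial and right proper, and its cofibrations are the monomorphisms. Hence $\gamma$ preserves pullbacks of fibrations, and pushforwards of fibrations along fibrations between fibrant objects.

As an ordinary category, $\mathbf X$ consists of the set-valued presheaves on a small category $\mathbb B$. A map is *$\kappa$-small* if its fibers have cardinality less than $\kappa$. For inaccessible $\kappa>|\mathbb B|$, such maps are closed under composition, pullback, and pushforward along one another.

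**Theorem 2.4** (Shulman 2019, Theorem 5.22 and §8). For every sufficiently large inaccessible $\kappa$ there is a $\kappa$-small fibration $\pi\colon\tilde U\to U$ in $\mathbf X$ with the following properties. The object $U$ is fibrant, and $\gamma\pi$ is univalent. If $A\to B$ is a monomorphism and $Y\to B$ is a $\kappa$-small fibration, then every pullback square from $Y|_A\to A$ to $\pi$ extends to one from $Y\to B$ (*realignment*).

For the passage from univalence of $\pi$ to that of $\gamma\pi$, see Apol and Petrowitsch (2025, Theorem 5.15).

**Lemma 2.5.** In a simplicial model category, let $p\colon Y\to B$ be a fibration between fibrant objects, and let $f\colon A\to B$ have cofibrant domain. Every lift of $\gamma f$ along $\gamma p$ is homotopic, as a lift, to the image of a lift of $f$ along $p$.

*Proof.* The map $\mathrm{Map}(A,Y)\to\mathrm{Map}(A,B)$ is a Kan fibration between derived mapping spaces. ∎

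### 2.4 Gluing

**Lemma 2.6.** Let $H\colon\mathcal C\to\mathcal D$ be a functor between ∞-categories with representable maps that preserves pullbacks of representable arrows. Let $\mathrm{Gl}(H)$ be the ∞-category of triples $Z=(Z_0,Z_1,HZ_0\to Z_1)$. Call an arrow representable if both components are representable and its square in $\mathcal D$ is a pullback. Then $\mathrm{Gl}(H)$ is an ∞-category with representable maps, and both projections are morphisms.

*Proof.* We have $\mathrm{Map}(A,Z)=\mathcal C(A_0,Z_0)\times_{\mathcal D(HA_0,Z_1)}\mathcal D(A_1,Z_1)$, so finite limits are componentwise. Let $f\colon Z'\to Z$ be representable. For every $A$ over $Z$ we have $H(f_0^*A_0)\simeq f_1^*HA_0$, which gives stability under pullback. For $V$ over $Z'$, equip $(f_{0*}V_0,f_{1*}V_1)$ with the transpose of
$$f_1^*H(f_{0*}V_0)\simeq H(f_0^*f_{0*}V_0)\to HV_0\to V_1.$$
Transposing the three terms in the formula for mapping spaces shows that this is $f_*V$. ∎

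## 3 ∞-type theories with universes and inductive types

### 3.1 Universes

Fix $\Lambda\le\omega$, the number of universes. We start from the ∞-type theory generated by a diagram $\mathrm{Ty}_\bullet$ indexed by the ordered set $[0,\Lambda]$ and a representable arrow $\partial\colon\mathrm{El}\to\mathrm{Ty}:=\mathrm{Ty}_\Lambda$. Let $\partial_n$ be the pullback of $\partial$ to $\mathrm{Ty}_n$.

An arity $\Theta$ extends to a diagram $\Theta_\bullet$ with $\Theta_\Lambda=\Theta$, by letting its type variables range over $\mathrm{Ty}_n$. Precisely, $1_n=1$. If $\Theta'\to\Theta$ declares a type variable, then $\Theta'_n=\Theta_n\times_\Theta\delta_*(\Delta\times\mathrm{Ty}_n)$. If it declares a term variable, then $\Theta'_n=\Theta_n\times_\Theta\Theta'$.

**Definition 3.1.** A *coding of level $m$* of an arrow $Y\to\Theta$ is a natural transformation $a\colon\Theta_\bullet\to\mathrm{Ty}_\bullet$ on $[m,\Lambda]$ together with an equivalence $Y\simeq a_\Lambda^*\mathrm{El}$ over $\Theta$.

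Thus $a_\Lambda$ is a type former, and the $a_n$ are codes for it that commute with decoding and with the inclusions of universes.

**Definition 3.2.** The *base theory* is obtained by adjoining codings of level $0$ of $\mathrm{id}_1$, of the composite polynomial $\partial\otimes\partial$, and of $P(\partial)$, and a coding of level $n+1$ of $\mathrm{Ty}_n\to1$ for each $n<\Lambda$.

The first three codings give unit, Σ- and Π-types with their η-rules. The last gives a closed type $\mathsf U_n$ whose terms form $\mathrm{Ty}_n$. From now on every representable arrow is a pullback of $\partial$, and representable arrows are closed under pushforward along one another. In particular, $\Theta_n$ is a context for $n<\Lambda$.

### 3.2 Signatures

Let $\mathbb T$ be an ∞-type theory under the base theory, and let $\Theta$ be an arity. We express strict positivity by adjoining sorts that are *not* representable.

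**Definition 3.3.** A *signature* over $\Theta$ is an ∞-type theory $\mathbb S$ obtained from $\mathbb T/\Theta$ in finitely many steps. Each step freely adjoins one of the following:

- a *sort*: an object $Y$ with an arrow to a positive arity $I$, its *index*;
- a *constructor*: a lift $A\to Y$ of a given arrow from a positive arity $A$ to the index of an earlier sort $Y$.

The *positive arities* at each stage are defined inductively. The terminal object is positive. If $A$ is positive and $\delta\colon\Delta\to A$ is a pullback of $\partial$, then $\Delta$ is positive, and so is $\delta_*(t^*Y)$ for every sort $Y\to I$ and every $t\colon\Delta\to I$.

The signature has *level $m$* if, for $m\le n\le\Lambda$, each of the finitely many arrows $\delta$ used in it becomes a pullback of $\partial_n$ after base change to $\Theta_n$.

**Example 3.4.** For identity types, take $\Theta=\mathrm{Ty}$, a sort $Y\to\mathrm{El}\times_{\mathrm{Ty}}\mathrm{El}$, and a constructor $\mathrm{El}\to Y$ over the diagonal. For $\mathbb N$, take a sort $Y\to1$ and constructors $1\to Y$ and $Y\to Y$. For W-types, take parameters $A,B$ and a constructor on the positive arity $(a:A,\ v:B(a)\to Y)$. These signatures have level $0$. Indices may mention earlier sorts and constructors, so inductive-inductive definitions are included.

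**Definition 3.5.** Let $F\colon\mathbb T\to\mathcal C$ be a morphism and $\Xi\to F\Theta$ an arrow. An *algebra over $\Xi$* is a morphism $\mathbb S\to\mathcal C/\Xi$ extending $\mathbb T/\Theta\to\mathcal C/F\Theta\to\mathcal C/\Xi$. Algebras form an ∞-category $\mathcal A(\Xi)$, whose arrows are the natural transformations restricting to the identity on $\mathbb T/\Theta$. The *comparison map* of $Z\to W$ at a sort $Y\to I$ is
$$Z(Y)\to Z(I)\times_{W(I)}W(Y).$$

**Lemma 3.6.**

1. Adjoining a sort with index $I$ replaces $\mathcal A(\Xi)$ by the ∞-category of algebras $Z$ with an arrow into $Z(I)$. Adjoining a constructor replaces it by the ∞-category of algebras $Z$ with a lift $Z(A)\to Z(Y)$.
2. A morphism of algebras is invertible if and only if its comparison maps are.
3. $\mathcal A(\Xi)$ has a terminal object and pullbacks, and evaluation at a positive arity preserves pullbacks. If $\mathcal C$ is a complete 1-category, the same holds for all connected limits.

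*Proof.* A morphism of algebras is cartesian at $\partial$, hence at every representable arrow. It is therefore the same as an algebra in the arrow ∞-category $\mathrm{Gl}(\mathrm{id}_{\mathcal C/\Xi})$. The universal property of the step now shows that the evident functor in (1) is an equivalence on the spaces of objects and of arrows. This proves (1), and (2) follows by induction.

For (3), the terminal algebra is the one in which every $Y\to I$ is invertible. If $\delta\colon\Delta\to A$ is a pullback of $\partial$ and $V$ lies over $\Delta$, then $\delta_*V\simeq A\times_{\partial_*\Delta}\partial_*V$. So positive arities are built from the sorts by operations that preserve the limits in question. By induction and (1), these limits exist and are computed sort by sort. ∎

An algebra is *typed* if each $Z(Y)\to Z(I)$ is given as a pullback of $\partial$. All its positive arities are then representable over $\Xi$. A *displayed algebra* over a typed algebra $W$ is a morphism $E\to W$ whose comparison maps are given as pullbacks of $\partial$. By Lemma 3.6(1), there are arrows
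$$\mathsf{Sec}\to\mathsf{Mot}\to\mathsf{Alg}\to\Theta \tag{1}$$
in $\mathbb T$ that classify, under every $F$, a typed algebra, a displayed algebra over it, and a section of the latter in $\mathcal A(\Xi)$.

Explicitly, $\mathsf{Alg}$ declares a type variable for each sort and a term variable for each constructor. The arity $\mathsf{Mot}$ likewise declares the motives and methods. A section consists of a dependent function for each sort and a homotopy for each constructor. After truncation these are the eliminators and their judgmental computation rules.

### 3.3 Admissible theories

**Definition 3.7.** An ∞-type theory is *admissible* if it is obtained from the base theory by a well-ordered sequence of steps of the following kinds.

- **(F)** Given a signature of level $m$ over an arity $\Theta$, adjoin an algebra $W$ over $\Theta$ and a coding of level $m$ of each sort $W(Y)\to W(I)$.
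- **(E)** Given $W$ from an earlier step (F), an arrow $f\colon\Xi\to\Theta$ from an arity, and a displayed algebra $E\to f^*W$, adjoin a section of it.
- **(O)** Given an arity $\Theta$ and $A\colon\Theta\to\mathrm{Ty}$, adjoin a section of $A^*\mathrm{El}\to\Theta$.

In (F), the object $W(I)$ is representable over $\Theta$, so it is an arity and $W(I)_n=W(I)\times_\Theta\Theta_n$.

**Example 3.8.** An ordinary inductive type is a step (F) followed by a step (E) for the generic displayed algebra. For identity types this gives the structure in $\mathbb I_\infty$, together with codes. Function extensionality and univalence, stated by saying that the canonical maps are equivalences, are steps (O). So are path constructors of any dimension and their propositional computation rules. The methods for path constructors are additional premises in $\Xi$.

## 4 The coherence theorem

**Theorem 4.1.** If $\mathbb T_\infty$ is admissible, then every cofibrant $\mathbb T_\infty$-theory is set-valued.

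We deduce this from a lifting property. Let $\gamma\colon\mathbf X\to\mathcal X$ be as in §2.3. Take the fibrations of $\mathbf X$ and all arrows of $\mathcal X$ as representable, and put $\mathcal G=\mathrm{Gl}(\gamma)$. Call $Z\in\mathcal G$ *good* if $Z_0$ is fibrant and $\gamma Z_0\to Z_1$ is invertible.

**Lemma 4.2.** If $A$ is good, then $\mathcal G(A,Z)\simeq\mathbf X(A_0,Z_0)$ for all $Z$. Hence the good objects form a category equivalent to that of fibrant objects of $\mathbf X$, on which the projection to $\mathcal X$ is $\gamma$. This category contains $1$ and is closed under pullbacks of fibrations and pushforwards of fibrations along fibrations.

*Proof.* Use the formula for mapping spaces in Lemma 2.6 and the preservation properties of $\gamma$. ∎

**Proposition 4.3.** Every morphism $M\colon\mathbb T_\infty\to\mathcal X$ lifts to a morphism $G\colon\mathbb T_\infty\to\mathcal G$ that sends $\partial$ to a fibration between good objects.

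By Lemma 4.2, such a $G$ sends arity arrows between arities to fibrations between good objects.

*Proof of Theorem 4.1.* Let $K$ be a theory, $M$ its democratic model, and $\mathcal X$ the presheaves on $M(*)$. Then $K\simeq\mathcal X(1,M-)$. Choose $G$ as above and put
$$\mathrm{Sp}\,K=\mathcal G(1,G-).$$
This is a theory, possibly in a larger universe, and it is set-valued by Lemma 4.2. The projection gives a morphism $\mathrm{Sp}\,K\to K$. It is a trivial fibration by Lemma 2.5, applied with $A=1$ to the images of arity arrows. If $K$ is cofibrant, it is therefore a retract of $\mathrm{Sp}\,K$. ∎

It remains to prove Proposition 4.3. By Lemma 4.2, lifting a generator whose boundary consists of good objects means finding a strict structure in $\mathbf X$ whose image under $\gamma$ is homotopic to the given one.

### 4.1 Splitting the universes

**Lemma 4.4.** The diagram $M(\mathrm{Ty}_\bullet)$ and the arrow $M(\partial)$ are presented by a diagram $\mathrm{Ty}_\bullet$ of monomorphisms between fibrant objects of $\mathbf X$ and a fibration $\partial\colon\mathrm{El}\to\mathrm{Ty}_\Lambda$, for which there are increasing inaccessible cardinals $\kappa_n>|\mathbb B|$, $n\le\Lambda$, with the following properties.

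1. $\partial_n$ is $\kappa_n$-small, and $\mathrm{Ty}_n\to1$ is $\kappa_{n+1}$-small for $n<\Lambda$.
2. Let $\Theta_\bullet$ be a diagram of monomorphisms on $[m,\Lambda]$. Let $Y\to\Theta_\Lambda$ be a fibration that is $\kappa_n$-small over $\Theta_n$ for each $n$. Then every coding of $\gamma Y$ in $\mathcal X$ is homotopic to the image of a coding of $Y$ in $\mathbf X$.

*Proof.* The projective model structure on diagrams indexed by $[m,\Lambda]$ presents diagrams in $\mathcal X$ (Lurie 2009, Proposition 4.2.4.4). Its cofibrant objects are the diagrams of monomorphisms, since a union of a chain of subobjects is a subobject. Choose a fibrant and cofibrant diagram $T_\bullet$ and a fibration $E\to T_\Lambda$ presenting the given data.

We choose $\kappa_n$, a universe $\pi_n\colon\tilde U_n\to U_n$ and an object $\mathrm{Ty}_n$ by recursion on $n$. Take $\kappa_n$ so large that Theorem 2.4 applies and that $E$, $T_\Lambda$ and all earlier choices have smaller cardinality.

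We arrange that the $\pi_n$ form a chain of pullback squares over monomorphisms. To do so, take the universe $U$ for $\kappa_n$. Realignment gives compatible pullback squares from the earlier $\pi_k$ to it. Factor $\operatorname{colim}_{k<n}U_k\to U$ as a monomorphism followed by a trivial fibration $U_n\to U$, and pull the universe back to $U_n$. The result still has the properties in Theorem 2.4.

Classify $E$ by a map $T_\Lambda\to U_0$. This gives maps $T_n\to U_n$ natural in $n$. Factor
$$T_n\amalg_{\operatorname{colim}_{k<n}T_k}\operatorname{colim}_{k<n}\mathrm{Ty}_k\to U_n$$
as a trivial cofibration followed by a fibration $q_n\colon\mathrm{Ty}_n\to U_n$. Then $T_\bullet\to\mathrm{Ty}_\bullet$ is a projective trivial cofibration. Let $\partial$ be the pullback of $\pi_\Lambda$ along $q_\Lambda$. It restricts to $E\to T_\Lambda$, so it presents $M(\partial)$. Property (1) holds by construction.

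For (2), realign successively along $\operatorname{colim}_{k<n}\Theta_k\to\Theta_n$. This gives $\chi\colon\Theta_\bullet\to U_\bullet$ and an isomorphism $Y\cong\chi_\Lambda^*\tilde U_\Lambda$.

Consider the space of pairs of a natural transformation $b\colon\gamma\Theta_\bullet\to\gamma U_\bullet$ and an equivalence $\gamma Y\simeq b_\Lambda^*\gamma\tilde U_\Lambda$. By univalence, $b_\Lambda$ and the equivalence are unique up to contractible choice. By univalence again, each $\gamma U_n\to\gamma U_\Lambda$ is a monomorphism, so $b$ is determined by $b_\Lambda$. The space is thus contractible.

A coding $a$ of $\gamma Y$ gives the point $\gamma q\circ a$ of this space, so it is a lift of $\gamma\chi$ along $\gamma q$, compatibly with the equivalences. Lemma 2.5 in the projective model structure replaces it by a strict lift $a'$ of $\chi$. The isomorphism $Y\cong\chi_\Lambda^*\tilde U_\Lambda\cong a_\Lambda'^*\mathrm{El}$ makes $a'$ the required coding. ∎

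### 4.2 Cofibrant algebras

Suppose that $G$ has been constructed on some stage, and fix a signature over an arity $\Theta$ of that stage. We also write $\Theta$ for its image in $\mathbf X$.

An algebra in $\mathbf X$ is *fibrant* if each $Z(Y)\to Z(I)$ is a fibration. A morphism is a *(trivial) fibration* if its comparison maps are. Both classes are closed under composition. An algebra is *cofibrant* if every trivial fibration onto it has a section.

Let $\Xi$ be fibrant. By Lemmas 3.6(1) and 4.2, fibrant algebras over $\Xi$ are equivalent to algebras in $\mathcal G$ whose sorts are fibrations between good objects. Hence $\gamma$ acts on fibrant algebras and preserves comparison maps. By Lemma 3.6(2), a fibration between fibrant algebras is trivial if and only if $\gamma$ inverts it.

**Lemma 4.5.** Let $E$ be a fibrant algebra over a fibrant $\Xi$, and let $V\to\gamma E$ be a morphism of algebras in $\mathcal X$. There is a fibration $E'\to E$ with $\gamma E'\simeq V$ over $\gamma E$.

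*Proof.* We use induction on the signature. At a sort $Y\to I$, put $B=E'(I)\times_{E(I)}E(Y)$. This object is fibrant, and $\gamma B$ is the codomain of the comparison map of $V\to\gamma E$. Let $E'(Y)\to B$ be a fibration presenting that map.

At a constructor $A\to Y$, the constructor of $E$ determines a map $E'(A)\to B$. The constructor of $V$, together with the homotopy saying that $V\to\gamma E$ preserves it, is a lift of this map to $\gamma E'(Y)$. Apply Lemma 2.5. ∎

Call an algebra over $\Xi$ *$\kappa$-small* if it sends the sorts, and the finitely many positive arities used to build the signature, to $\kappa$-small maps into $\Xi$.

**Proposition 4.6.** For every algebra $W$ in $\mathbf X$ over $\Theta$ there is a trivial fibration $W'\to W$ such that, for every $f\colon\Xi\to\Theta$:

1. $f^*W'$ is cofibrant;
2. if $\kappa>|\mathbb B|$ is inaccessible and $f^*W$ is $\kappa$-small, then the sorts of $f^*W'$ are $\kappa$-small over $\Xi$.

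*Proof.* For a map $V\to B$, let $V^+$ be its partial map classifier in $\mathbf X/B$. A *filling structure* is a retraction over $B$ of the monomorphism $V\to V^+$. Equivalently, it is a choice of solutions to all lifting problems of monomorphisms against $V\to B$, compatible with pullback of the monomorphism. A map with a filling structure is a trivial fibration.

For $Z\to f^*W$, write $Z(Y)\to B_Y(Z)$ for the comparison map at $Y$. Let $\mathcal F(\Xi)$ be the category of algebras over $f^*W$ with a filling structure on each comparison map. Its morphisms preserve the chosen solutions. We will take $W'$ to be the initial object of $\mathcal F(\Theta)$.

*Step 1: initial objects exist.* The category $\mathcal F(\Xi)$ has the terminal object $f^*W$. It has connected limits by Lemma 3.6(3), with solutions chosen componentwise. So it is complete.

Let $\mu$ be an infinite regular cardinal exceeding $|\mathbb B|$ and the cardinalities of the presheaves $f^*W(A)$, where $A$ ranges over the sorts and positive arities used in the signature. Put $\lambda=2^\mu$. We claim that every $Z\in\mathcal F(\Xi)$ has a subobject with at most $\lambda$ elements.

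Define the *entries* of an element of a positive arity by induction. Elements of the terminal arity have none. An element of $Z(\Delta)$ has the entries of its image in $Z(A)$. An element of $Z(\delta_*t^*Y)$ consists of an element $a$ of $Z(A)$ and a map to $Z(Y)$ from the fiber of $Z(\Delta)$ over $a$. Its entries are those of $a$ and the values of this map. Since $Z(\delta)$ is a pullback of $f^*W(\delta)$, an element has fewer than $\mu$ entries, and it is determined by them and by its image in $f^*W$. Similarly, the entries of an element of $Z(Y)^+$ are those of its index and the values of the partial map.

Consider the least family of subsets of the sorts of $Z$ that

- is closed under restriction along arrows of $\mathbb B$;
- contains the entries of the index of each of its members;
- contains the value of each constructor and each retraction at every argument whose entries it contains.

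This family is reached in $\mu$ steps, and it has at most $\lambda$ elements because $\lambda^\mu=\lambda$. By induction on the signature it is a subalgebra $Z'$, with $Z'(A)$ consisting of the elements whose entries lie in the family. It is closed under the retractions. This proves the claim.

By Freyd's initial object theorem, $\mathcal F(\Xi)$ has an initial object. It has no proper subobjects, so its sorts have at most $\lambda$ elements.

*Step 2: initial objects are stable.* We construct a right adjoint $E\mapsto E^\sharp$ of $f^*\colon\mathcal F(\Theta)\to\mathcal F(\Xi)$, together with its counit, by induction on the signature. At a sort $Y$, the counit on earlier stages gives a map $f^*B_Y(E^\sharp)\to B_Y(E)$. Put
$$E^\sharp(Y)=B_Y(E^\sharp)\times_{f_*B_Y(E)}f_*E(Y).$$
For any $V$ over $B_Y(E^\sharp)$, lifts $V\to E^\sharp(Y)$ correspond naturally to maps $f^*V\to E(Y)$ over $B_Y(E)$.

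Taking $V=E^\sharp(A)$ shows that there is exactly one way to define a constructor $A\to Y$ on $E^\sharp$ so that the counit and the map to $W$ preserve it. Since $f^*$ preserves monomorphisms, lifting problems against $E^\sharp(Y)\to B_Y(E^\sharp)$ transpose to lifting problems against $E(Y)\to B_Y(E)$. This defines the filling structure.

The same correspondence gives, sort by sort, a bijection between maps $Z\to E^\sharp$ and maps $f^*Z\to E$. One of them preserves a constructor or the chosen solutions exactly when the other does. Thus $f^*$ is a left adjoint, and $f^*W'$ is initial in $\mathcal F(\Xi)$.

*Step 3: cofibrancy.* Put $Z=f^*W'$ and let $q\colon E\to Z$ be a trivial fibration. For each sort consider the square
$$\begin{array}{ccc}E(Y)&=&E(Y)\\ \downarrow&&\downarrow\\ E(Y)^+&\to&B_Y(E)\times_{B_Y(Z)}Z(Y).\end{array}$$
The bottom map is given by the projection and by $E(Y)^+\to Z(Y)^+\to Z(Y)$. The right map is the comparison map of $q$, so the square has a diagonal. These diagonals are filling structures on $E$ that $q$ preserves. By initiality, $q$ has a section. This proves (1).

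*Step 4: size.* Smallness can be tested over representable presheaves. By Step 2 we may therefore assume that $\Xi$ is representable. If $f^*W$ is $\kappa$-small, we can take $\mu<\kappa$ in Step 1, and then $\lambda<\kappa$. ∎

### 4.3 Proof of the lifting property

*Proof of Proposition 4.3.* We construct $G$ by recursion along the presentation. We maintain the condition that the algebra of each step (F) is sent to an algebra that is cofibrant after every base change. At limit stages the lifts assemble, because the stage is the colimit of the earlier ones.

Lift $\mathrm{Ty}_\bullet$ and $\partial$ by Lemma 4.4. Pullbacks and pushforwards preserve monomorphisms, so for every arity $\Theta$ the diagram $\Theta_\bullet$ is sent to a diagram of monomorphisms between good objects. The arrows coded in Definition 3.2 are sent to fibrations, and they are small at the required levels by Lemma 4.4(1). Their codings lift by Lemma 4.4(2).

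*Step (O).* This is Lemma 2.5.

*Step (F).* Let $V$ be the given algebra in $\mathcal X$, with its codings. We first present it by a fibrant algebra $W$, by induction on the signature. At a sort, $W(I)_\bullet$ is projectively cofibrant and $\mathrm{Ty}_\bullet$ is projectively fibrant. So the given natural transformation is presented by a strict one $a\colon W(I)_\bullet\to\mathrm{Ty}_\bullet$, and we put $W(Y)=a_\Lambda^*\mathrm{El}$. At a constructor we use Lemma 2.5.

For $n\ge m$, the restriction of $W$ to $\Theta_n$ is $\kappa_n$-small, since over $\Theta_n$ both its sorts and the arrows $\delta$ of the signature are pullbacks of $\partial_n$. Let $W'\to W$ be given by Proposition 4.6. Then $W'$ is fibrant, it is cofibrant after every base change, and $\gamma W'\simeq\gamma W\simeq V$. Each $W'(Y)\to W'(I)$ is $\kappa_n$-small over $W'(I)_n$. Transport the codings of $V$ to $\gamma W'$ and lift them by Lemma 4.4(2).

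*Step (E).* We have a fibration $p\colon E\to Z$ of fibrant algebras, with $Z$ cofibrant, and a section $\sigma$ of $\gamma p$. By Lemma 4.5 there is a fibration $q\colon E'\to E$ such that $\gamma q$ is equivalent to $\sigma$ over $\gamma E$. Then $pq$ is a fibration inverted by $\gamma$, hence a trivial fibration. It has a section $t$, and $qt$ is a strict section of $p$.

In the ∞-category of algebras over $\gamma Z$, both $\gamma E'$ and $\gamma Z$ are terminal. So $\gamma t$ agrees with the equivalence identifying $\gamma q$ with $\sigma$. Therefore $\gamma(qt)\simeq\sigma$ as sections of algebras, which includes the computation homotopies. ∎

**Corollary 4.7.** Let $\mathbb T_\infty$ be admissible. For an arity $\Theta$ and any object $x$, truncation gives an equivalence $\mathbb T_\infty(\Theta,x)\simeq\mathbb T(\tau\Theta,\tau x)$. The same holds for a signature and its positive arities.

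*Proof.* The theory $y(\Theta)$ is set-valued, so $y(\Theta)\simeq\tau^*\tau_!y(\Theta)\simeq\tau^*y(\tau\Theta)$.

A morphism $\mathbb S\to\mathcal X$ consists of a morphism from $\mathbb T_\infty$, a global section of the image of $\Theta$, and an algebra over that section. These lift to $\mathcal G$ by Proposition 4.3, Lemma 2.5, and Lemma 4.5 with $E$ terminal. A positive arity $A$ is then sent to a good object. For $K=y(A)$, the element $\mathrm{id}_A$ therefore lifts to $\mathrm{Sp}\,K$. So $y(A)$ is a retract of a set-valued theory, and we conclude as before. ∎

The data of a step (F), (E) or (O) are diagrams of arities and positive arities. Hence any list of such rules, written in ordinary syntax with silent use of earlier judgmental equalities, lifts uniquely to an admissible ∞-type theory.

## 5 Internal languages with higher inductive types

**Definition 5.1.** A *higher signature* is a signature with finitely many *path constructors*. A path constructor is a pair of lifts $l,r\colon Q\to Y$ of one arrow from a positive arity $Q$ to the index of a sort $Y$.

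In the presence of identity types, we enlarge the objects in (1) by one datum for each path constructor:

- $\mathsf{Alg}$ gets a term $p(q):l(q)=r(q)$ for $q:W(Q)$;
- $\mathsf{Mot}$ gets a term $\bar p(\bar q):p(q)_*\,l(\bar q)=r(\bar q)$ for $\bar q:E(Q)$ over $q$;
- $\mathsf{Sec}$ gets a term of $\mathrm{apd}_s(p(q))=\bar p(s(q))$ for $q:W(Q)$.

The last type is well formed because the section $s$ is natural with respect to $l$ and $r$. To *adjoin the higher inductive type* is to adjoin a section $D$ of $\mathsf{Alg}\to\Theta$, codings of its sorts at the level of the signature, and a section of $D^*\mathsf{Sec}\to D^*\mathsf{Mot}$. This is a sequence of steps (F), (O), (E), (O).

On the categorical side, let $R(\mathcal C)$ be a model of the preceding rules and $\theta$ an element of $\Theta$ over $\Gamma\in\mathcal C$. Let $\mathcal H(\theta)$ be the ∞-category of algebras over $\theta$ with sorts in $\mathcal C/\Gamma$, equipped with a homotopy $l\simeq r$ over the index for each path constructor. An object is *stably initial* if it is initial after base change along every $\Gamma'\to\Gamma$.

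**Example 5.2.** The pushout of $B\xleftarrow{f}A\xrightarrow{g}C$ has constructors $i\colon B\to Y$ and $j\colon C\to Y$ and the path constructor $if,jg\colon A\to Y$. Its algebras are cocones. The hub-and-spoke presentations of truncations are higher signatures. So are the definitions of the Cauchy reals and the surreals in Chapter 11 of the book (Univalent Foundations Program 2013).

**Definition 5.3.** An admissible theory is *standard* if it is obtained from the base theory by adjoining identity types at level $0$, function extensionality, univalence of each $\mathsf U_n$, and then a well-ordered list of items of the following kinds:

1. higher inductive types;
2. *axioms*, that is, steps (O) whose type is $(-1)$-truncated in every extensional model;
3. steps (F), (E) or (O) whose arity $\Theta$, respectively $\Xi$, is a context.

Propositional resizing and excluded middle are axioms. The third kind allows path constructors of any dimension and with any premises, provided that parameters and motives range over universes.

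A morphism $M\to M'$ in $\mathrm{Th}(\mathbb T)$ is a *weak equivalence* if $LM\to LM'$ is an equivalence. We write $\mathrm{Loc}$ for localization at these morphisms.

**Theorem 5.4.** Let $\mathbb T$ be the truncation of a standard ∞-type theory. Then $M\mapsto LM$ induces an equivalence
$$\mathrm{Loc}(\mathrm{Th}(\mathbb T))\simeq\mathrm{Th}(\mathbb T^e).$$
If the list has no items of the third kind, then $\mathrm{Th}(\mathbb T^e)$ is the following ∞-category. An object is a small locally cartesian closed ∞-category with univalent arrows $p_n\colon\tilde u_n\to u_n$ for $n<\Lambda$, such that:

- each listed higher signature has a stably initial algebra for every parameter, and the listed axioms hold;
- $p_n$ and $u_n\to1$ are pullbacks of $p_{n+1}$ whenever $n+1<\Lambda$;
- the pullbacks of $p_n$ contain the identities and are closed under composition, diagonals and pushforward;
- for a listed signature of level $m\le n$, the sorts of the initial algebra are pullbacks of $p_n$ whenever the type variables of the parameter are.

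A morphism is a functor preserving finite limits, pushforwards, these initial algebras, and each $p_n$.

### 5.1 Proof of the theorem

Let $F\colon\mathrm{Th}(\mathbb T)\subset\mathrm{Th}(\mathbb T_\infty)\to\mathrm{Th}(\mathbb T^e)$ be the reflection. Besides Theorem 4.1, we need to know that the additional rules do not change it.

**Proposition 5.5.** For $M\in\mathrm{Th}(\mathbb T)$, the morphism of $\mathbb I_\infty$-models underlying the unit $M\to FM$ is $\eta\colon M\to R(LM)$. In particular, the unit is a trivial fibration.

*Proof of the equivalence in Theorem 5.4.* The objects $\mathrm{Ty}$ and $\mathrm{El}$ generate $\mathbb T_\infty$ under finite limits and pushforwards, so restriction to $\mathbb I_\infty$ is conservative. By Proposition 5.5, $F$ therefore inverts exactly the weak equivalences. By Theorem 2.2(2), trivial fibrations in $\mathrm{Th}(\mathbb T^e)$ are invertible. We check the hypotheses of Proposition 2.3.

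(1) By Theorem 4.1, the domains and codomains of the generating cofibrations of $\mathrm{Th}(\mathbb T_\infty)$ lie in $\mathrm{Th}(\mathbb T)$, as does every cell complex built from them. By transfinite induction, cell complexes in $\mathrm{Th}(\mathbb T)$ are thus computed in $\mathrm{Th}(\mathbb T_\infty)$. The same holds for pushouts of cofibrations along arrows between cofibrant objects. The reflection preserves colimits.

(2) By the small object argument, it suffices that $F$ invert every trivial fibration $f$. The units are trivial fibrations, so $Ff$ is one by cancellation, and hence it is invertible.

(3) Let $K$ be cofibrant and let $FK\to N$ be given. Factor $K\to N$ in $\mathrm{Th}(\mathbb T_\infty)$ as a cofibration $K\to K'$ followed by a trivial fibration. By Theorem 4.1, $K'$ lies in $\mathrm{Th}(\mathbb T)$. By Proposition 5.5 and cancellation, $FK'\to N$ is a trivial fibration. So it is an equivalence under $FK$. ∎

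To prove Proposition 5.5, we fix $M$ and build $\mathbb T_\infty$ from $\mathbb I_\infty$ one step at a time. In the next two lemmas, $\mathbb T'\to\mathbb T''$ is such a step. We assume that $\eta$ has been lifted to a reflection $M\to N$ into extensional $\mathbb T'$-models, and we lift it to a reflection for $\mathbb T''$.

**Lemma 5.6.** The reflection lifts if the step adjoins a section of an arrow whose codomain is a context.

*Proof.* Pushing the arrow forward to $1$ gives an object $x$ with $\mathbb T''\simeq\mathbb T'/x$. So $\mathrm{Th}(\mathbb T'')\simeq y(x)/\mathrm{Th}(\mathbb T')$, and reflections lift to coslices. ∎

Now let $\mathsf{Sec}\to\mathsf{Mot}\to\mathsf{Alg}\to\Theta$ be any arrows of $\mathbb T'$, with $\Theta$ an arity. In an extensional model, consider the base change of $\mathsf{Sec}\to\mathsf{Mot}$ along an element $d$ of $\mathsf{Alg}$ over some context. Call $d$ *universal* if this base change is invertible. Call it *inductive* if the base change is surjective on components over every context.

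**Lemma 5.7.** Suppose that, in every extensional model, the universal elements over each element of $\Theta$ form an empty or contractible space. Suppose that the step adjoins a section $D$ of $\mathsf{Alg}\to\Theta$ and then does one of the following.

- (a) It adjoins a section of $D^*\mathsf{Sec}\to D^*\mathsf{Mot}$. Here we assume that $\mathsf{Mot}\to\mathsf{Alg}$ is an arity arrow and that inductive elements are universal.
- (b) It inverts that arrow. Here we assume that $\eta$ sends the values of $D$ to universal elements.

Then the reflection lifts. Moreover, the extensional $\mathbb T''$-models form the subcategory of extensional $\mathbb T'$-models whose objects have a universal element over each element of $\Theta$ and whose morphisms preserve universal elements.

*Proof.* Let $N'$ be an extensional $\mathbb T'$-model. Its universal elements form a subpresheaf of $N'(\mathsf{Alg})$, which maps to $N'(\Theta)$ by a monomorphism. In any $\mathbb T''$-structure on $N'$, the values of $D$ are universal. Given such a $D$, the remaining datum is unique, since the arrow concerned is invertible. So the space of $\mathbb T''$-structures is contractible if that monomorphism is surjective, and it is empty otherwise.

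Suppose that $N'$ has this structure, and let $f\colon M'\to N'$ be a $\mathbb T'$-morphism from any $\mathbb T''$-model. A lift of $f$ to a $\mathbb T''$-morphism consists first of a homotopy $fD\simeq Df$ over $N'(\Theta)$. The space of these is contractible if $f$ sends the values of $D$ to universal elements, and it is empty otherwise. In case (a) the lift also includes a homotopy between two lifts through an invertible map, which is a contractible choice. This proves the last assertion.

We claim that $\eta$ sends the values of $D$ to universal elements. In case (b) this is assumed. In case (a), let $\theta$ be an element of $M(\Theta)$ over $\Gamma$. Take a substitution into $\eta\Gamma$ and an element of $N(\mathsf{Mot})$ over the corresponding restriction of $\eta D(\theta)$. Both lift to $M$, because $\eta$ is a trivial fibration. The section given in $M$ provides an element of $M(\mathsf{Sec})$ over the lift, and we apply $\eta$ to it. Thus $\eta D(\theta)$ is inductive, hence universal.

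Every element of $N(\Theta)$ comes from $M$. So $N$ is a $\mathbb T''$-model and $\eta$ is a $\mathbb T''$-morphism. For the same reason, a $\mathbb T'$-morphism $g\colon N\to N'$ lifts to $\mathbb T''$ if and only if $g\eta$ does. The equivalence of mapping spaces induced by $\eta$ therefore restricts to $\mathbb T''$-morphisms. ∎

**Lemma 5.8.** For a higher signature, an element of $\mathsf{Alg}$ over $\theta$ in an extensional model is the same as an object of $\mathcal H(\theta)$. It is inductive if and only if it is stably initial, if and only if it is universal. In particular, the hypotheses of Lemma 5.7(a) hold.

*Proof.* In $R(\mathcal C)$, every arrow of $\mathcal C$ is a pullback of $\partial$ in a unique way, and terms of identity types are homotopies. This gives the first assertion. It also shows that every morphism $E\to W$ between the underlying algebras is displayed, in a unique way.

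To lift such a morphism to $\mathcal H(\theta)$, with $W$ fixed, is to give for each path constructor a homotopy $l\simeq r$ in $E$ lying over $p$. This is a term $\bar p$ as above. To lift a section $s$ is to identify the image of $p$ under $s$ with $\bar p\circ s$, and that image is $\mathrm{apd}_s(p)$. Both identifications are immediate for reflexivity paths, and they follow for all paths because reflexivity is invertible. Thus the elements of $\mathsf{Mot}$ over $W$ are the arrows into $W$ in $\mathcal H(\theta)$, and the fibers of $\mathsf{Sec}$ are their spaces of sections.

By Lemma 3.6(3), $\mathcal H(\theta)$ has finite limits, computed on underlying algebras. Suppose that every arrow into $W$ has a section. Sections of products and equalizers show that $\mathrm{Map}(W,Z)$ is nonempty and connected for every $Z$. Applying this to the cotensors $Z^{S^k}$ shows that it is contractible, so $W$ is initial. Conversely, if $W$ is initial, all spaces of sections are contractible. Apply both statements after every base change. Finally, initial objects are unique up to contractible choice. ∎

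*Proof of Proposition 5.5.* We present $\mathbb T_\infty$ over $\mathbb I_\infty$ in the following order.

1. Adjoin Π-types without codes, and then function extensionality.
2. For each $n<\Lambda$, adjoin the closed type $\mathsf U_n$, the decoding $\mathrm{Ty}_n:=\mathsf U_n^*\mathrm{El}\to\mathrm{Ty}$, and univalence.
3. Adjoin the arrows $\mathrm{Ty}_n\to\mathrm{Ty}_{n+1}$ over $\mathrm{Ty}$, and the codes for the $\mathsf U_n$ and for unit, Σ-, Π- and identity types.
4. Adjoin the listed items in order, but put the codes of a higher inductive type after its other rules.

This gives the same theory. No rule precedes one that it mentions, and an object equipped with an equivalence to $\mathsf U_n^*\mathrm{El}$ is no additional datum.

The codes for a type former consist of lifts $\Theta_n\to\mathrm{Ty}_n$ over $\mathrm{Ty}$ for $m\le n<\Lambda$, and of homotopies between the two resulting lifts $\Theta_n\to\mathrm{Ty}_{n+1}$ for $n+1<\Lambda$. As $\Theta_n$ is a context, Lemma 5.6 applies to them. It also applies to the other rules in (2) and (3), and to items of the third kind.

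Higher inductive types fall under Lemma 5.7(a) by Lemma 5.8. Axioms, including function extensionality, fall under it with $\mathsf{Sec}=\mathsf{Mot}=\mathsf{Alg}$.

For Π-types we use Lemma 5.7(b). The arity $\Theta$ declares $A$ and $B$, and $\mathsf{Alg}$ declares a type $Q$ and a term $f:Q,\,x:A\vdash\mathrm{app}(f,x):B(x)$. The arrow $\mathsf{Sec}\to\mathsf{Mot}$ is the induced map from the terms of $Q$ to the pushforward of the terms of $B$. The universal elements are the pushforwards in $\mathcal C$, so they are unique. The hypothesis on $\eta$ is the result recalled after Theorem 2.2.

At limit stages the lifts assemble into a reflection, since mapping spaces between models of a colimit are the corresponding limits. ∎

*Proof of the description in Theorem 5.4.* We follow the same presentation, starting from Theorem 2.2(1). By Lemma 5.7, Π-types cut out the locally cartesian closed ∞-categories and functors. Function extensionality then holds, because pushforwards preserve diagonals.

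The type $\mathsf U_n$ and its decoding amount to an arrow $p_n$, and the univalence axiom says that $p_n$ is univalent. Then $\mathrm{Ty}_n\to\mathrm{Ty}$ is a monomorphism. Inclusions of universes and codes are thus unique if they exist, and all morphisms preserve them. They exist exactly under the stated closure conditions. Higher inductive types and axioms are described by Lemmas 5.7 and 5.8. ∎

### 5.2 Exhaustive hierarchies and examples

Let $\Lambda=\omega$. A democratic model is *exhaustive* if every type in every context has a code in some $\mathsf U_n$. For an extensional model this says that every arrow is a pullback of some $p_n$.

**Theorem 5.9.** Suppose that $\Lambda=\omega$ and that all signatures in the standard theory have finite level. Then $M\mapsto LM$ identifies the localization of the category of exhaustive models of $\mathbb T$ with the full subcategory of exhaustive objects of $\mathrm{Th}(\mathbb T^e)$.

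*Proof.* For a model $K$ of $\mathbb T_\infty$, replace $\mathrm{Ty}$ by the union of the images of the $\mathrm{Ty}_n$ for $n<\omega$, and replace $\mathrm{El}$ by its preimage. All rules restrict, by induction along the presentation. For terms and homotopies this is clear. For a type former, a parameter has finitely many type variables, so it lifts to $\Theta_n$ for large $n$, where the former has a code. Let $K^\flat$ be the largest democratic model contained in the result.

The functor $(-)^\flat$ is right adjoint to the inclusion of exhaustive models, and it preserves set-valued models and extensional models.

For $M\in\mathrm{Th}(\mathbb T)$, the map $M^\flat\to(FM)^\flat$ is a trivial fibration: terms lift by Proposition 5.5, and types lift because their codes are terms. By cancellation, $F(M^\flat)\to(FM)^\flat$ is a trivial fibration between extensional models, hence invertible. So $(-)^\flat$ preserves weak equivalences, and the adjunction descends to the localizations (Cisinski 2019, Proposition 7.1.14).

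Its unit is invertible, so the induced left adjoint is fully faithful. By Theorem 5.4, its image consists of the $N$ with $N^\flat\simeq N$. ∎

**Corollary 5.10.** Let $\mathcal C$ be a locally cartesian closed ∞-category with finite colimits and a stable natural numbers object. Suppose that every finite set of arrows is classified by one univalent arrow whose pullbacks contain the identities and are closed under composition, diagonals, pushforward and fiberwise finite colimits.

Then $\mathcal C\simeq LM$ for a contextual category $M$ with Σ-, Π- and identity types, function extensionality, $0$, $1$, $+$, $\mathbb N$ and pushouts, judgmental computation on all point constructors, and a cumulative hierarchy of univalent universes strictly closed under these type formers.

*Proof.* Finite colimits in $\mathcal C$ are stable under pullback. Choose $p_0$ classifying $\mathbb N\to1$, and choose $p_{n+1}$ classifying $p_n$ and $u_n\to1$. Apply Theorem 5.4. ∎

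Every Grothendieck ∞-topos, regarded as small in a larger universe, satisfies the hypothesis with the object classifiers for large inaccessible cardinals. It therefore interprets type theory with universes strictly closed under parametrized pushouts. The strict model is $M$, rather than a model category presenting the ∞-topos.

## 6 Conclusion and future work

We have proved the internal language conjecture for type theories with univalent universes and higher inductive-inductive types, with the usual judgmental computation rules. Three questions remain.

First, the proof uses inaccessible cardinals, in Lemma 4.4, to close the universes strictly under Π-types. We do not know whether Theorem 4.1 can be proved without them.

Second, a point constructor with a judgmental rule may not take paths in the types being defined as arguments. Path constructors of higher dimension are covered by Theorem 4.1 without restriction, but by Theorem 5.4 only when parameters and motives range over universes. Removing that condition requires an analogue of Lemma 5.8 for the full syntax of Kaposi and Kovács (2020).

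Third, our morphisms preserve the chosen universes. We have not treated the formulation of Maruyama (2026), in which having enough strict universes is only a property of a model.
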